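\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Finiteness of Stable Minimal Hypersurfaces]
{Finiteness of Stable Minimal Hypersurfaces in the Hyperbolic Space\\
with Lipschitz Asymptotic Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Lipschitz hypersurface at infinity of $\HH^{n+1}$ bounds only finitely many stable minimal hypersurfaces with a given number of ends if $n\le5$, and only finitely many area-minimizing ones if $n\le6$. Their number is bounded in terms of the Lipschitz character of the boundary. In particular, every Lipschitz Jordan curve bounds finitely many stable minimal disks. This was known for generic $C^{3,\alpha}$-curves and is false for quasicircles.
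\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\R^n$ be a closed hypersurface, viewed as a subset of the ideal boundary of $\HH^{n+1}=\{(x,t):x\in\R^n,\ t>0\}$. The asymptotic Plateau problem asks for a complete hypersurface $\Sigma$ with
\begin{equation}\label{eq-Plateau}
H_\Sigma=0,\qquad \partial_\infty\Sigma=\Gamma .
\end{equation}
Anderson \cite{An82} constructed area-minimizing solutions, and Hardt and Lin \cite{HL} proved that they are regular near infinity if $\Gamma$ is $C^1$. The solution is unique if $\Gamma$ bounds a star-shaped domain \cite{HL} or a mean convex domain \cite{Lin}. In general, it is not unique \cite{An83,HW}.

Much less is known about the number of solutions, even for $n=2$. Coskunuzer \cite{Co} proved that a generic $C^{3,\alpha}$ Jordan curve bounds finitely many least area planes. Alexakis and Mazzeo \cite{AM} obtained generic finiteness for minimal surfaces of each fixed genus. These results come from the Sard--Smale theorem and do not apply to a given curve. Huang, Lowe and Seppi \cite{HLS} asked which cardinalities the set of solutions can have, and recorded the folklore conjecture that no Jordan curve bounds a one-parameter family of minimal surfaces. They also constructed a quasicircle which bounds uncountably many stable minimal disks. To our knowledge, it has remained open whether a smooth Jordan curve, or a polygon, can bound infinitely many stable minimal disks or infinitely many area-minimizing surfaces.

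In this paper, we answer this question in the negative for all Lipschitz boundaries.

Denote by $\cG(L,R)$ the family of nonempty compact sets $\Gamma\subset\bar B_R\subset\R^n$ with the following property. For each $p\in\Gamma$, there are Cartesian coordinates $x=(x',x_n)$ centered at $p$ and an $L$-Lipschitz function $\varphi$ on $\R^{n-1}$ such that
\begin{equation}\label{eq-chart}
\Gamma\cap B_1=\{x_n=\varphi(x')\}\cap B_1 .
\end{equation}
After a dilation, any closed hypersurface which is locally a Lipschitz graph belongs to some $\cG(L,R)$. Our main result is the following.

\begin{theorem}\label{thm-main}
Let $\Gamma\in\cG(L,R)$, and consider the connected, properly embedded minimal hypersurfaces $\Sigma\subset\HH^{n+1}$ with $\partial_\infty\Sigma\subset\Gamma$.

{\rm(i)} If $2\le n\le5$, the number of those which are stable and have at most $m$ ends is bounded by a constant depending only on $n$, $L$, $R$, and $m$.

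{\rm(ii)} If $2\le n\le6$, the number of those which are area-minimizing is bounded by a constant depending only on $n$, $L$, and $R$.
\end{theorem}

\begin{corollary}\label{cor-main}
Let $\Gamma\subset\R^2$ be a Jordan curve which is locally a Lipschitz graph. Among the connected, properly embedded stable minimal surfaces bounded by $\Gamma$, only finitely many are disks, only finitely many are area-minimizing, and there are at most countably many in all. In particular, $\Gamma$ bounds no one-parameter family of such surfaces.
\end{corollary}

No bound on the genus is assumed. By the example in \cite{HLS}, the Lipschitz curve in Corollary \ref{cor-main} cannot be replaced by a quasicircle. Stability is essential to our argument, and we prove nothing about families of unstable surfaces. The constants in Theorem \ref{thm-main} come from compactness and are not explicit.

Our analysis near infinity has parallels with that of Han, Shen and Wang \cite{HSW} for minimal graphs over convex planar domains with corners. They trap the solution near a corner between solutions over model domains with the same singularity, and control the models by hyperbolic isometries and the maximum principle. Two facts are central there: the solution over an infinite sector is unique, and solutions whose boundaries agree near a corner are close to each other near that corner. We prove counterparts of both facts for Lipschitz boundaries, without convexity, and use them to count solutions. The proof has two steps.

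In the first step, the sector is replaced by the region below an entire Lipschitz graph. Bounded star-shaped domains on the two sides of this graph provide two barriers, and a weighted energy estimate shows that the barriers coincide. Consequently, near infinity every stable solution is a union of Lipschitz graphs. Moreover, two solutions which are close on a large compact set are close in $L^2$ on the whole hypersurface.

In the second step, we use these $L^2$-estimates in place of a boundary expansion, which is unavailable at this regularity. They reduce \eqref{eq-Plateau} near a stable solution to one analytic equation in one variable. If this equation were trivial, the solution could be moved upward indefinitely. This last argument goes back to Tomi \cite{To}. See \cite{HS,MY,Mo} for compact surfaces with regular boundaries, and \cite{An83} for closed surfaces in quasi-Fuchsian manifolds.

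Section \ref{sec-model} treats entire Lipschitz graphs. Section \ref{sec-local} contains the structure of solutions near infinity and the localization estimate. The reduction to one variable and the proof of Theorem \ref{thm-main} are in Section \ref{sec-finite}.

\section{Solutions over Lipschitz Graphs}\label{sec-model}

In this section, we prove that an entire Lipschitz graph at infinity bounds exactly one minimal hypersurface of bounded curvature. From now on, $2\le n\le6$.

A \emph{hypersurface} means a connected, complete, two-sided immersion, up to reparametrization. For $U\subset\HH^{n+1}$, we write $\Sigma\cap U$ for the preimage of $U$ in $\Sigma$. We denote by $\nu$ the Euclidean unit normal and by $A$ the hyperbolic second fundamental form. A minimal hypersurface is stable if the form
$$Q(f)=\int_\Sigma\big(|\nabla f|^2+(n-|A|^2)f^2\big)$$
is nonnegative on $C_c^\infty(\Sigma)$. We use three known facts.

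First, a minimal hypersurface satisfies
\begin{equation}\label{eq-curv}
|A|\le C(n)
\end{equation}
if it is stable and $n\le5$, or if it is properly embedded and area-minimizing and $n\le6$. For $n=2$, this is due to Schoen \cite{Sc}. For $n=3,4,5$, it follows by the usual blow-up argument from the theorem that complete two-sided stable minimal hypersurfaces in $\R^{n+1}$ are flat \cite{CL,CLMS,Ma}. The area-minimizing case is part of the classical regularity theory \cite{Si}. A bound on $A$ implies bounds on all its derivatives. Hence, a sequence of minimal hypersurfaces with uniformly bounded $A$ and convergent base points has a smooth \emph{pointed limit} along a subsequence. The limit need not be proper.

Second, let $\Sigma$ be properly immersed and minimal, with $\partial_\infty\Sigma\subset\Gamma\subset\bar B_R$. Comparison with hemispheres gives
\begin{equation}\label{eq-hull}
\dist(x,\Gamma)\le t\le R\quad\text{on }\Sigma .
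\end{equation}
If $G$ is the graph of an $L$-Lipschitz function $\varphi$, then $\dist(x,G)\le t$ implies
\begin{equation}\label{eq-wedge}
|x_n-\varphi(x')|\le(1+L)t .
\end{equation}

Third, let $\Omega\subset\R^n$ be a bounded smooth domain which is strictly star-shaped with respect to a point $P$. Then $\partial\Omega$ bounds a minimal hypersurface which is a radial graph over a hemisphere centered at $P$, continuous up to the boundary \cite{GS}. Its dilates about $P$ foliate $\HH^{n+1}$. So it is area-minimizing and satisfies \eqref{eq-curv}.

A horizontal graph $x_n=u(x',t)$ is minimal if and only if
\begin{equation}\label{eq-graph}
\operatorname{div}\bigg(\frac{t^{-n}Du}{\sqrt{1+|Du|^2}}\bigg)=0,
\end{equation}
where $D$ is the Euclidean gradient in $(x',t)\in\R^n_+$. Set $U_r=\{|x'|<r,\ 0<t<r\}$. For Lipschitz functions $w$ with compact support in $\R^n_+$, we have Hardy's inequality
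\begin{equation}\label{eq-Hardy}
\int w^2t^{-n-2}\le\frac4{(n+1)^2}\int w_t^2\,t^{-n}.
\end{equation}

\begin{lemma}\label{lem-energy}
Let $u_1,u_2$ solve \eqref{eq-graph} in $U_{2r}$, and set $v=u_1-u_2$. Assume $|Du_i|\le K$ and $|v|\le Kt$. Then,
\begin{equation}\label{eq-energy}
\int_{U_r}v^2t^{-n-2}\le Cr^{-n-2}\int_{U_{2r}}v^2,
\end{equation}
where $C$ depends only on $n$ and $K$.
\end{lemma}

\begin{proof}
The function $v$ satisfies $\operatorname{div}(t^{-n}a\,Dv)=0$, where $a$ is a symmetric matrix with eigenvalues in $[c(K),1]$. For $\delta>0$, the function $w=(v-\delta)_+$ vanishes near $t=0$. Take $\zeta\in C_c^\infty(\{|x'|<2r,\ |t|<2r\})$ with $0\le\zeta\le1$, $\zeta=1$ on $U_r$, and $|D\zeta|\le C/r$. Set $\eta=\zeta^{(n+2)/2}$. Testing the equation with $\eta^2w$, we get
$$\int|D(\eta w)|^2t^{-n}\le C\int w^2|D\eta|^2t^{-n}.$$
By \eqref{eq-Hardy} and Young's inequality,
\begin{align*}
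\int w^2\Big(\frac\zeta t\Big)^{n+2}&\le Cr^{-2}\int w^2\Big(\frac\zeta t\Big)^{n}\\
&\le\frac12\int w^2\Big(\frac\zeta t\Big)^{n+2}+Cr^{-n-2}\int_{U_{2r}}w^2 .
\end{align*}
All integrals are finite. We absorb the first term on the right, let $\delta\to0$, and repeat the argument for $-v$.
\end{proof}

The next result takes the place of the uniqueness theorem for sectors in \cite{HSW}.

\begin{theorem}\label{thm-model}
Let $G$ be the graph of an $L$-Lipschitz function $\varphi$ on $\R^{n-1}$. There is a solution $u$ of \eqref{eq-graph} in $\R^n_+$, with $|Du|\le K(n,L)$, which has the following property. If $\Sigma$ is a minimal hypersurface with bounded $A$ contained in $\{\dist(x,G)\le t\}$, then the image of $\Sigma$ is the graph of $u$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Consider a minimal hypersurface which satisfies \eqref{eq-curv}, \eqref{eq-wedge}, and $\nu_n\ge0$. We claim that it is a graph over $\R^n_+$ with gradient bounded by some $K(n,L)$.

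Suppose there is no positive lower bound for $\nu_n$ depending only on $n$ and $L$. By translations and dilations, we obtain a sequence of such hypersurfaces through $(0,1)$ with $\nu_n\to0$ at this point. A pointed limit satisfies \eqref{eq-wedge} for some $L$-Lipschitz function. On it, the Jacobi field $\nu_n/t$ of the Killing field $e_n$ is nonnegative and has a zero, so it vanishes identically. The limit then contains a line parallel to $e_n$, which contradicts \eqref{eq-wedge}.

Hence $\nu_n\ge c(n,L)>0$. By completeness, the projection to $\R^n_+$ along $e_n$ is a covering, and therefore a diffeomorphism. This proves the claim.

\emph{Step 2.} We construct a lower barrier. Assume $\varphi(0)=0$, and set $b_k=3(1+L)k$. The domain
$$\{|x'|<k,\ -2b_k<x_n<\varphi(x')-1/k\}$$
is strictly star-shaped with respect to $P_k=-b_ke_n$. By smoothing its radial function, we get smooth domains $\Omega_k$, strictly star-shaped with respect to $P_k$, such that $\bar\Omega_k\cap G=\emptyset$ and $\partial\Omega_k\to G$ on compact sets. Let $S_k$ be the minimal radial graph bounded by $\partial\Omega_k$, and $E_k$ the open region between $S_k$ and $\Omega_k$.

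Let $\Sigma$ be as in the statement. We claim that $\Sigma\cap E_k=\emptyset$. Dilate $E_k$ about $P_k$ by a factor $\lambda\in(0,1]$. For small $\lambda$, the dilate is disjoint from $\bar\Sigma$, and for every $\lambda$ its ideal boundary lies in $\bar\Omega_k$, away from $G$. So a first contact with $\bar\Sigma$ occurs at a point of $\HH^{n+1}$. A pointed limit of $\Sigma$ through this point touches the dilate of $S_k$ from one side, and coincides with it by the strong maximum principle. This is impossible, since $\dist(x,G)\le t$ on $\bar\Sigma$. The claim follows.

By \eqref{eq-hull}, a point with $t<\dist(x,\partial\Omega_k)$ lies in $E_k$ if and only if $x\in\Omega_k$. Hence all $S_k$ with $k$ large meet a fixed compact set. Take a pointed limit with base points in this set. It lies in $\{\dist(x,G)\le t\}$. The outer normal of $S_k$ has a positive radial component, and the radial directions from $P_k$ converge to $e_n$ on compact sets. So $\nu_n\ge0$ in the limit. By Step 1, the limit is the graph of a solution $u^-$ in $\R^n_+$ with
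$$|Du^-|\le K,\qquad|u^--\varphi|\le(1+L)t .$$

Let $X$ be a point with $x_n<u^-(x',t)$. For large $k$ in our subsequence, the ray from $P_k$ through $X$ meets $S_k$ beyond $X$, and hence $X\in E_k$. Therefore, $x_n\ge u^-$ on $\Sigma$. Using the other side of $G$, we obtain in the same way a solution $u^+$, with the same bounds, such that $x_n\le u^+$ on $\Sigma$. Neither $u^-$ nor $u^+$ depends on $\Sigma$.

\emph{Step 3.} Set $v=u^+-u^-$. Since $|v|\le2(1+L)t$, the right-hand side of \eqref{eq-energy} is bounded independently of $r$. So $v^2t^{-n-2}$ is integrable on $\R^n_+$. On $U_{2r}$, we have
$$r^{-n-2}v^2\le2^{n+2}v^2t^{-n-2}.$$
By dominated convergence, the right-hand side of \eqref{eq-energy} tends to zero as $r\to\infty$. Hence $u^+=u^-$. The image of $\Sigma$ lies in the graph of this function, and equals it by completeness.
\end{proof}

\section{Local Structure at Infinity}\label{sec-local}

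In this section, we describe stable solutions near $\Gamma$ and prove that their behavior there is controlled by their behavior on compact sets.

Fix $L$ and $R$, and let $\Gamma\in\cG(L,R)$. For $n\le5$, denote by $\cS(\Gamma)$ the set of properly immersed stable minimal hypersurfaces with $\partial_\infty\Sigma\subset\Gamma$. For $n=6$, denote by $\cS(\Gamma)$ the set of properly embedded area-minimizing hypersurfaces with $\partial_\infty\Sigma\subset\Gamma$. In both cases, \eqref{eq-curv} and \eqref{eq-hull} hold. Note also that $\cG(L,R)$ is compact under Hausdorff convergence, by the Arzel\`a--Ascoli theorem applied to the charts \eqref{eq-chart}.

\begin{lemma}\label{lem-sheets}
There are constants $r>0$ and $K$, depending only on $n$ and $L$, with the following property. Let $\Sigma\in\cS(\Gamma)$ and $p\in\Gamma$. In the coordinates \eqref{eq-chart}, set
$$Z_p=\{(x',t)\in U_{4r},\ |x_n|<1/4\}.$$
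Then $\Sigma\cap Z_p$ has finitely many components, and each of them is the graph of a solution $u$ of \eqref{eq-graph} in $U_{4r}$ with
$$|Du|\le K,\qquad|u-\varphi|\le Kt .$$
\end{lemma}

\begin{proof}
If $r$ is small, \eqref{eq-hull} implies \eqref{eq-wedge} on $\Sigma\cap\bar Z_p$, and in particular $|x_n|<1/8$ there. Let $K_0$ be the constant in Theorem \ref{thm-model}. We claim that, for small $r$,
$$|\nu_n|\ge\tfrac12(1+K_0^2)^{-1/2}\quad\text{on }\Sigma\cap Z_p .$$
Otherwise, the inequality fails at points $(x_k,t_k)\in\Sigma_k\in\cS(\Gamma_k)$ with $t_k\to0$. Move these points to $(0,1)$ by translations and dilations. Along a subsequence, the rescaled $\Gamma_k$ converge to an entire $L$-Lipschitz graph $G$, and the rescaled $\Sigma_k$ have a pointed limit in $\{\dist(x,G)\le t\}$. This contradicts Theorem \ref{thm-model}.

Thus the projection $\Sigma\cap Z_p\to U_{4r}$ is a proper local diffeomorphism. Since $U_{4r}$ is simply connected, it is a trivial finite covering.
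\end{proof}

We fix this $r$ and call the above components \emph{sheets}. Let $q\in\Gamma$ be a point of the ideal boundary of $Z_p$ with $|q'|<4r$. The number of sheets equals the number of components accumulating at $q$ of the part of $\Sigma$ in a small Euclidean neighborhood of $q$. So this number does not depend on the coordinates and is locally constant on $\Gamma$. Its maximum over $\Gamma$ is the \emph{multiplicity} of $\Sigma$. We write $\cS_m(\Gamma)$ for the set of $\Sigma\in\cS(\Gamma)$ with multiplicity at most $m$.

By \eqref{eq-hull} and Lemma \ref{lem-sheets}, the function $t$ has no critical points on $\Sigma\cap\{t<4r\}$. Hence, for $\varepsilon<4r$, the set $\Sigma\cap\{t\ge\varepsilon\}$ is compact and connected, and the components of $\Sigma\cap\{t<\varepsilon\}$ correspond to the ends. In particular, $\Sigma$ has finitely many ends.

Let $v$ be the difference of two solutions of \eqref{eq-graph} with bounded gradients. Interior estimates on the Euclidean ball $B\subset\R^n_+$ with center $(x',t)$ and radius $t/2$ yield
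\begin{equation}\label{eq-interior}
\Big(\frac{|v|}t+|Dv|+t|D^2v|\Big)^2(x',t)\le C\int_Bv^2t^{-n-2}.
\end{equation}

\begin{lemma}\label{lem-mult}
If $\Sigma\in\cS(\Gamma)$ is embedded, its multiplicity is at most the number of its ends. If it is also area-minimizing, its multiplicity is one.
\end{lemma}

\begin{proof}
Each component $\Gamma_0$ of $\Gamma$ separates $\R^n$. The sheets at $p\in\Gamma_0$ are disjoint graphs, so they are linearly ordered, starting from the inner side of $\Gamma_0$. This order is preserved as $p$ moves. Hence, for small $\varepsilon$ and each $j$, the $j$-th sheets along $\Gamma_0$ form an open and closed subset of $\Sigma\cap\{t<\varepsilon\}$. This proves the first assertion.

Since $\Sigma$ separates $\HH^{n+1}$, two adjacent sheets have opposite orientations. By \eqref{eq-energy} and \eqref{eq-interior}, the hyperbolic distance between them tends to zero as $t\to0$. Remove two facing geodesic balls of radius one from these sheets at a small height, and join their boundaries by a thin cylinder. This produces a homologous hypersurface with less area.
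\end{proof}

We say that $\Sigma'$ is \emph{$\varepsilon$-close} to $\Sigma$ if there is an embedding $F:\Sigma\cap\{t\ge\varepsilon\}\to\Sigma'$ whose image contains $\Sigma'\cap\{t\ge2\varepsilon\}$, such that the two immersions, compared through $F$, differ by at most $\varepsilon$ in $C^{\lfloor1/\varepsilon\rfloor}$. We write $\Sigma_k\to\Sigma$ if $\Sigma_k$ is $\varepsilon_k$-close to $\Sigma$ for some $\varepsilon_k\to0$.

\begin{lemma}\label{lem-compact}
Let $\Gamma_k\to\Gamma$ in $\cG(L,R)$ and $\Sigma_k\in\cS_m(\Gamma_k)$. Then, along a subsequence, $\Sigma_k\to\Sigma$ for some $\Sigma\in\cS_m(\Gamma)$.
\end{lemma}

\begin{proof}
On a minimal hypersurface, the function $b=-\log t$ satisfies $|\nabla b|\le1$ and $\Delta b=n-|\nabla b|^2\ge n-1$. For $\varepsilon\le r$, the divergence theorem and Lemma \ref{lem-sheets} give
$$(n-1)\,\big|\Sigma_k\cap\{t\ge\varepsilon\}\big|\le\big|\Sigma_k\cap\{t=\varepsilon\}\big|\le C(n,L,R,m,\varepsilon).$$
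By \eqref{eq-curv}, intrinsic unit balls have areas bounded below. So the connected sets $\Sigma_k\cap\{t\ge\varepsilon\}$ have diameters in $\Sigma_k$ bounded independently of $k$.

Take a highest point of $\Sigma_k$ as the base point. Its height is between $4r$ and $R$. By the diameter bounds, a pointed limit $\Sigma$ is proper and $\Sigma_k\to\Sigma$. Stability and \eqref{eq-hull} pass to the limit. So does the bound on the number of sheets, if we use charts which are limits of charts for $\Gamma_k$. For $n=6$, the limit is embedded and area-minimizing by the compactness theorem for boundaries of sets of least perimeter.
\end{proof}

By \eqref{eq-curv}, the hypersurfaces in $\cS(\Gamma)$ have uniformly bounded geometry. So the Sobolev embeddings and the elliptic estimates in the spaces $H^j(\Sigma)$ hold with uniform constants. The \emph{normal graph} of a function $\psi$ on $\Sigma$ is the immersion $X\mapsto\exp_X(\psi(X)N(X))$, where $N$ is the hyperbolic unit normal.

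The following lemma is our counterpart of the localization lemma in \cite{HSW}.

\begin{lemma}\label{lem-local}
Let $\Gamma_k\to\Gamma$, and let $\Sigma_k,\Sigma_k'\in\cS_m(\Gamma_k)$ both converge to $\Sigma$. Then, for large $k$, $\Sigma_k'$ is the normal graph over $\Sigma_k$ of a function $\psi_k$, and $\|\psi_k\|_{H^6(\Sigma_k)}\to0$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence. Choose a bounded number of points of $\Gamma_k$ such that every point of $\Gamma_k$ is within $r/4$ of one of them. We may assume that these points and their charts converge. By \eqref{eq-hull}, every point of $\Sigma_k\cap\{t\le r/4\}$ lies over $\bar U_{r/2}$ in a sheet of one of these charts.

In each chart, the convergence matches the sheets of $\Sigma_k$ and of $\Sigma_k'$ with those of $\Sigma$, and hence with each other. Let $v_k$ be the difference of the two functions in a matched pair. Then $|v_k|\le2Kt$, and $v_k\to0$ locally uniformly in $U_{4r}$. So $v_k\to0$ in $L^2(U_{4r})$, and Lemma \ref{lem-energy} gives
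$$\int_{U_{2r}}v_k^2t^{-n-2}\to0 .$$
By \eqref{eq-interior}, the quantity $|v_k|/t+|Dv_k|+t|D^2v_k|$ tends to zero on $U_r$, both uniformly and in $L^2(t^{-n}dx'dt)$. The measure $t^{-n}dx'dt$ is comparable to the hyperbolic area of a sheet. Therefore, over $U_{3r/4}$, the sheet of $\Sigma_k'$ is the normal graph over the sheet of $\Sigma_k$ of a function which tends to zero in $C^2$ and in $L^2$. For each fixed $\varepsilon$, the same holds over $\Sigma_k\cap\{t\ge\varepsilon\}$ by the convergence.

Each of these representations is a locally defined map from $\Sigma_k$ to $\Sigma_k'$ along normal geodesics. By the implicit function theorem, two such maps which agree at a point agree on any connected set containing it where both are defined. By the choice of the matching, they agree in $\{t\ge\varepsilon\}$. A lower point lying over $\bar U_{r/2}$ in two charts is joined to $\{t=\varepsilon\}$ by a path in $\Sigma_k$ of Euclidean length at most $(1+K)\varepsilon$. If $\varepsilon$ is small, this path stays over $U_{3r/4}$ in both charts. So the maps fit together to a map $\Sigma_k\to\Sigma_k'$. It is a proper local diffeomorphism, and a highest point has one preimage. Hence it is a diffeomorphism.

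We have obtained $\psi_k$ with $\psi_k\to0$ in $C^2\cap L^2$. Both hypersurfaces are minimal, so $\psi_k$ solves a homogeneous linear elliptic equation whose coefficients are bounded with all derivatives. Interior estimates give $\|\psi_k\|_{H^6}\le C\|\psi_k\|_{L^2}$.
\end{proof}

We also need a linear version of Lemma \ref{lem-energy}.

\begin{lemma}\label{lem-gap}
There are positive constants $c,C,\tau$, depending only on $n$, $L$, and $R$, such that, for any $\Sigma\in\cS(\Gamma)$ and $f\in H^1(\Sigma)$,
$$Q(f)\ge c\int_\Sigma f^2-C\int_{\Sigma\cap\{t\ge\tau\}}f^2 .$$
\end{lemma}

\begin{proof}
By density, we may assume $f\in C_c^\infty(\Sigma)$. Suppose first that $f$ is supported in one sheet. There, $J=|\nu_n|/t$ is a positive Jacobi field comparable to $1/t$. With $f=Jw$, we obtain from \eqref{eq-Hardy}
$$Q(f)=\int_\Sigma J^2|\nabla w|^2\ge c\int|Dw|^2t^{-n}\ge c\int w^2t^{-n-2}\ge c\int_\Sigma f^2 .$$

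In general, take a bounded number of functions $\eta_0,\dots,\eta_l$ on the half-space, with bounded Euclidean gradients, such that $\sum\eta_i^2=1$ on $\Sigma$. We require that $\eta_0$ vanish for $t\le r/8$ and that each other $\eta_i$ be supported in some $Z_p$. Then $|\nabla\eta_i|\le Ct$ and $Q(\eta_0f)\ge0$. Hence,
$$Q(f)=\sum_iQ(\eta_if)-\sum_i\int_\Sigma|\nabla\eta_i|^2f^2\ge c\int_\Sigma(1-\eta_0^2)f^2-C\int_\Sigma t^2f^2 .$$
Since $t\le R$, the result follows by taking $\tau$ small.
\end{proof}

\section{The Number of Stable Solutions}\label{sec-finite}

In this section, we reduce the problem near a given $\Sigma\in\cS_m(\Gamma)$ to one variable and prove Theorem \ref{thm-main}.

We first note that a Jacobi field $f\in H^1(\Sigma)$ which is not identically zero has no zeros. Indeed, $Q(|f|)=Q(f)=0$ and $Q\ge0$. So $|f|$ is also a Jacobi field, and it is positive by the strong maximum principle.

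Fix $\chi\in C_c^\infty(\Sigma)$ with $\chi\ge0$ and $\chi\not\equiv0$. Consider any sequences $\Gamma_k\to\Gamma$ and $\Sigma_k\to\Sigma$ with $\Sigma_k\in\cS_m(\Gamma_k)$. We use the embeddings in the definition of convergence to identify compact parts of $\Sigma$ with parts of $\Sigma_k$, and thus regard $\chi$ as a function on $\Sigma_k$. Objects on $\Sigma_k$ carry the index $k$. Constant sequences are allowed, so all statements apply to $\Sigma$ as well.

\begin{lemma}\label{lem-positive}
There is a constant $c>0$ such that, for large $k$ and any $f\in H^1(\Sigma_k)$,
\begin{equation}\label{eq-positive}
Q_k(f)+\Big(\int_{\Sigma_k}\chi f\Big)^2\ge c\|f\|_{H^1(\Sigma_k)}^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq-curv}, it suffices to prove this with the $L^2$-norm on the right. If that fails, then along a subsequence there are $f_k$ with
$$\|f_k\|_{L^2}=1,\qquad Q_k(f_k)\to0,\qquad\int\chi f_k\to0 .$$
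The $f_k$ are bounded in $H^1$. A subsequence converges on compact sets, weakly in $H^1$ and strongly in $L^2$, to some $f\in H^1(\Sigma)$. By Lemma \ref{lem-gap}, $f\not\equiv0$. Since $Q_k\ge0$, the Cauchy--Schwarz inequality gives $Q_k(f_k,w)\to0$ for each $w\in C_c^\infty(\Sigma)$. So $f$ is a Jacobi field and has no zeros. This contradicts $\int\chi f=0$.
\end{proof}

Let $\cH(\psi)$ be the mean curvature of the normal graph of $\psi$, normalized so that its linearization at $0$ is $-\Delta+n-|A|^2$. It is a universal analytic function of $(\psi,\nabla\psi,\nabla^2\psi)$, with coefficients depending on $A$ and $\nabla A$, and $\cH(0)=0$. For $n\le6$, the space $H^4$ is a Banach algebra and $H^6\subset C^2$. Hence $\cH_k$ extends to a bounded holomorphic map from a ball about $0$ in the complexified $H^6(\Sigma_k)$ to the complexified $H^4(\Sigma_k)$. The radius and the bound are independent of $k$. By a \emph{zero} of $\cH_k$, we mean a real-valued zero in this ball.

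For $s\in\mathbb C$, consider the equation
\begin{equation}\label{eq-modified}
\cH_k(\psi)+\chi\int_{\Sigma_k}\chi\psi=s\chi .
\end{equation}
By \eqref{eq-positive} and elliptic estimates, the linearization of its left-hand side at $0$ is an isomorphism $H^6\to H^4$, with a uniformly bounded inverse. The implicit function theorem provides $\delta,\delta'>0$, independent of large $k$, such that \eqref{eq-modified} has a unique solution $\psi_k(s)$ with $\|\psi_k(s)\|_{H^6}<\delta'$ for each $|s|<\delta$. This solution is holomorphic in $s$, is real for real $s$, and satisfies $\|\psi_k(s)\|_{H^6}\le C|s|$. We take $C\delta<\delta'$, and set
$$g_k(s)=s-\int_{\Sigma_k}\chi\psi_k(s).$$
Then
\begin{equation}\label{eq-reduced}
\cH_k(\psi_k(s))=g_k(s)\chi .
\end{equation}
Conversely, any small zero $\psi$ of $\cH_k$ solves \eqref{eq-modified} with $s=\int\chi\psi$, and hence equals $\psi_k(s)$. So the small zeros of $\cH_k$ correspond bijectively to the small real zeros of $g_k$. Write $\psi(s)$ and $g$ for the corresponding objects on $\Sigma$. Then $0$ is an isolated zero of $\cH$ if and only if $g\not\equiv0$. In this case, we say that $\Sigma$ is \emph{isolated}.

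\begin{lemma}\label{lem-Hurwitz}
If $\Sigma$ is isolated, there are $\varepsilon>0$ and $N$ such that, for large $k$, $\cH_k$ has at most $N$ zeros with $H^6$-norm less than $\varepsilon$.
\end{lemma}

\begin{proof}
Fix $s$. Any subsequence of $\psi_k(s)$ has a further subsequence converging in $C^2$ on compact sets. The limit solves \eqref{eq-modified} on $\Sigma$ and has $H^6$-norm at most $C|s|$. By uniqueness, it is $\psi(s)$. Thus $g_k\to g$ pointwise. The $g_k$ are holomorphic and uniformly bounded, so the convergence is locally uniform. By Hurwitz's theorem, the number of zeros of $g_k$ in a fixed small disk about $0$ is eventually at most the order of vanishing of $g$ at $0$.
\end{proof}

\begin{lemma}\label{lem-isolated}
Every $\Sigma\in\cS_m(\Gamma)$ is isolated.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of non-isolated elements of $\cS_m(\Gamma)$, and suppose $\mathcal D\ne\emptyset$. By Lemma \ref{lem-Hurwitz}, a limit of elements of $\mathcal D$ belongs to $\mathcal D$. So by Lemma \ref{lem-compact}, the height
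$$T(\Sigma)=\max_\Sigma t$$
attains its maximum over $\mathcal D$ at some $\Sigma$. For this $\Sigma$, we have $g\equiv0$. By \eqref{eq-reduced}, the normal graph $\Sigma_s$ of $\psi(s)$ is minimal for all small real $s$. It stays within a bounded distance of $\Sigma$, so it is proper and $\partial_\infty\Sigma_s\subset\Gamma$.

\emph{Step 1.} We prove that $\Sigma_s\in\cS_m(\Gamma)$ for small $s$. The normal velocity $J_s$ of the family is a Jacobi field in $H^1(\Sigma_s)$. It is the product of $\psi'(s)$ and a function which tends to $1$ uniformly as $s\to0$. Since $g\equiv0$, we have $\int_\Sigma\chi\psi'(s)=1$. Hence $\int_\Sigma\chi J_s\ne0$ for small $s$.

The stability form $Q_s$ of $\Sigma_s$, pulled back to $\Sigma$, converges to $Q$ in norm on $H^1(\Sigma)$. By \eqref{eq-positive}, it is nonnegative on the hyperplane $\{\int_\Sigma\chi f=0\}$ for small $s$. Any $f\in H^1$ can be written as $aJ_s+f_0$ with $f_0$ in this hyperplane. Then $Q_s(f)=Q_s(f_0)\ge0$, and so $\Sigma_s$ is stable.

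For $n=6$, we must also check that $\Sigma_s$ is embedded and area-minimizing. By Lemmas \ref{lem-sheets} and \ref{lem-mult}, $\Sigma$ has a tubular neighborhood of uniform width. So $\Sigma_s$ is embedded. Take cutoff functions $\eta_i\in C_c^\infty(\Sigma)$ with uniformly bounded derivatives, equal to $1$ on sets exhausting $\Sigma$. For $\sigma$ between $0$ and $s$, the function $\cH(\eta_i\psi(\sigma))$ vanishes on these sets, and therefore tends to zero in $L^2$, uniformly in $\sigma$. We integrate the first variation formula in $\sigma$ and use $\psi'(\sigma)\in L^2$. It follows that the change of area from $\Sigma$ to the graph of $\eta_i\psi(s)$ tends to zero as $i\to\infty$. If a compact modification decreased the area of $\Sigma_s$, then the same modification of this graph would, for large $i$, give a competitor for $\Sigma$ with less area. Hence $\Sigma_s$ is area-minimizing.

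Finally, the number of sheets at $p$ is the number of intersections with the segment $\{x'=0,\ t=r,\ |x_n|<1/4\}$. These intersections are transversal, so their number does not change for small $s$. It suffices to check this at one point of each of the finitely many components of $\Gamma$. Thus $\Sigma_s\in\cS_m(\Gamma)$.

\emph{Step 2.} Since $\Sigma_s$ is stable, $J_s$ has no zeros. At a highest point of $\Sigma_s$, the normal is vertical. Hence
\begin{equation}\label{eq-up}
T(\Sigma_{s'})>T(\Sigma_s)
\end{equation}
for all $s'$ sufficiently close to $s$ on one side of $s$. In particular, $\Sigma_{s'}\ne\Sigma_s$ for these $s'$, and $\Sigma_{s'}\to\Sigma_s$ as $s'\to s$. By Lemma \ref{lem-local}, $\Sigma_s$ is not isolated. Thus $\Sigma_s\in\mathcal D$ for all small $s$. Now \eqref{eq-up} with $s=0$ contradicts the choice of $\Sigma$.
\end{proof}

\begin{theorem}\label{thm-count}
For any $\Gamma\in\cG(L,R)$, the number of elements of $\cS_m(\Gamma)$ is bounded by a constant depending only on $n$, $L$, $R$, and $m$.
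\end{theorem}

\begin{proof}
We first show that $\cS_m(\Gamma)$ is finite. Otherwise, by Lemma \ref{lem-compact}, a sequence of distinct elements converges to some $\Sigma\in\cS_m(\Gamma)$. By Lemma \ref{lem-local}, they are the normal graphs over $\Sigma$ of distinct zeros of $\cH$ which tend to $0$ in $H^6$. This contradicts Lemma \ref{lem-isolated}.

Next, suppose that the cardinality of $\cS_m(\Gamma_k)$ tends to infinity for some $\Gamma_k\in\cG(L,R)$. We may assume $\Gamma_k\to\Gamma$. By Lemma \ref{lem-compact}, for each $\varepsilon>0$ and all large $k$, every element of $\cS_m(\Gamma_k)$ is $\varepsilon$-close to one of the finitely many elements of $\cS_m(\Gamma)$. After passing to a subsequence, we find $\Sigma\in\cS_m(\Gamma)$, numbers $\varepsilon_k\to0$, and subsets $\mathcal T_k\subset\cS_m(\Gamma_k)$ with cardinalities tending to infinity, all of whose elements are $\varepsilon_k$-close to $\Sigma$.

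Choose $\Sigma_k\in\mathcal T_k$. Lemma \ref{lem-local} applies to every choice of $\Sigma_k'\in\mathcal T_k$. Hence, for large $k$, the elements of $\mathcal T_k$ are the normal graphs over $\Sigma_k$ of distinct zeros of $\cH_k$, whose $H^6$-norms tend to zero uniformly. This contradicts Lemmas \ref{lem-Hurwitz} and \ref{lem-isolated}.
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{cor-main}]
A properly embedded hypersurface in $\HH^{n+1}$ is complete and two-sided. By Lemma \ref{lem-mult}, the hypersurfaces in (i) belong to $\cS_m(\Gamma)$, and those in (ii) belong to $\cS_1(\Gamma)$. Hence Theorem \ref{thm-main} follows from Theorem \ref{thm-count}.

For Corollary \ref{cor-main}, we dilate $\Gamma$ so that it belongs to some $\cG(L,R)$. A disk has one end, so the first two assertions are special cases of Theorem \ref{thm-main}. By Lemma \ref{lem-sheets}, $\cS(\Gamma)$ is the union of the finite sets $\cS_m(\Gamma)$, and is therefore countable.
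\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} S. Alexakis, R. Mazzeo, \emph{Renormalized area and properly embedded minimal surfaces in hyperbolic 3-manifolds}, Comm. Math. Phys. 297 (2010), 621--651.

\bibitem{An82} M. Anderson, \emph{Complete minimal varieties in hyperbolic space}, Invent. Math. 69 (1982), 477--494.

\bibitem{An83} M. Anderson, \emph{Complete minimal hypersurfaces in hyperbolic $n$-manifolds}, Comment. Math. Helv. 58 (1983), 264--290.

\bibitem{CL} O. Chodosh, C. Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. 233 (2024), 1--31.

\bibitem{CLMS} O. Chodosh, C. Li, P. Minter, D. Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem{Co} B. Coskunuzer, \emph{Minimal planes in hyperbolic space}, Comm. Anal. Geom. 12 (2004), 821--836.

\bibitem{GS} B. Guan, J. Spruck, \emph{Hypersurfaces of constant mean curvature in hyperbolic space with prescribed asymptotic boundary at infinity}, Amer. J. Math. 122 (2000), 1039--1060.

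\bibitem{HSW} Q. Han, W. Shen, Y. Wang, \emph{Minimal graphs in the hyperbolic space with singular asymptotic boundaries}, arXiv preprint, March 2016.

\bibitem{HL} R. Hardt, F.-H. Lin, \emph{Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space}, Invent. Math. 88 (1987), 217--224.

\bibitem{HS} R. Hardt, L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.

\bibitem{HLS} Z. Huang, B. Lowe, A. Seppi, \emph{Uniqueness and non-uniqueness for the asymptotic Plateau problem in hyperbolic space}, arXiv:2309.00599.

\bibitem{HW} Z. Huang, B. Wang, \emph{Counting minimal surfaces in quasi-Fuchsian three-manifolds}, Trans. Amer. Math. Soc. 367 (2015), 6063--6083.

\bibitem{Lin} F.-H. Lin, \emph{On the Dirichlet problem for minimal graphs in hyperbolic space}, Invent. Math. 96 (1989), 593--612.

\bibitem{Ma} L. Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

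\bibitem{MY} W. Meeks, S.-T. Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. 179 (1982), 151--168.

\bibitem{Mo} F. Morgan, \emph{On finiteness of the number of stable minimal hypersurfaces with a fixed boundary}, Indiana Univ. Math. J. 35 (1986), 779--833.

\bibitem{Sc} R. Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 111--126.

\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, Canberra, 1983.

\bibitem{To} F. Tomi, \emph{On the local uniqueness of the problem of least area}, Arch. Rational Mech. Anal. 52 (1973), 312--318.

\end{thebibliography}

\end{document}
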